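# Plan First, Sample Later: Six Feistel Rounds Are Indifferentiable from a Random Permutation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Feistel networks are a standard way to turn random functions into an invertible random permutation. When the round functions are public, the appropriate security notion is indifferentiability. Five rounds are known to fail, a 2008 proof for six rounds was refuted, and the best positive result uses eight. We prove that six rounds suffice, which determines the number of rounds exactly. The obstacle for earlier simulators is that completing one evaluation chain can fix values that another chain still needs. Our simulator first completes all relevant chains over formal variables. It then uses linear algebra to find an order in which the permutation can realize them, and only afterward samples concrete values. It runs in polynomial time, and a distinguisher making $q$ queries has advantage $\mathrm{poly}(q)/2^n$, where $2n$ is the block length.

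## 1 INTRODUCTION

Many cryptographic proofs model a hash function as a public random function, or a block cipher as a family of public random permutations. The Feistel network builds the second object from the first. With secret round functions, four rounds give a strong pseudorandom permutation (Luby and Rackoff, 1988). With public round functions, one asks for *indifferentiability* (Maurer et al., 2004). A simulator with access to a random permutation must then invent round functions that explain it, without seeing the distinguisher's own permutation queries.

How many rounds does this take? Coron et al. (2008) showed that five are insufficient and gave a proof for six. Holenstein et al. (2011) broke that six-round simulator and proved the result for fourteen rounds. The number was later reduced to ten (Dai and Steinberger, 2015; Dachman-Soled et al., 2016) and then to eight (Dai and Steinberger, 2016). To our knowledge, the cases of six and seven rounds have remained open.

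All of these simulators detect partial evaluations of the network and complete them, reserving two rounds to force agreement with the permutation. Two things can go wrong. Completions can set off too many further completions, and one completion can use up a value reserved for another. With six rounds there is no room to keep detection and adaptation apart.

We settle the question with a simulator that plans a whole batch of completions before it samples any value (Section 3). We show that the plan stays polynomially small and that its permutation queries can be put in a consistent order. It follows that six rounds are necessary and sufficient (Section 4). The improvement is in the number of rounds: our polynomial loss is much larger than the $O(q^8/2^n)$ known for eight rounds.

**Related work.** Mandal et al. (2012) proved that six rounds are *publicly* indifferentiable, meaning that the simulator is told the distinguisher's permutation queries. We keep their rule of completing every pair of middle inputs, but we must handle hidden queries. Formal variables have also been used to search for indifferentiability attacks. Appendix A discusses these connections and the techniques we borrow.

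## 2 SETUP

We first fix notation for Feistel networks, then recall indifferentiability, and finally introduce the formal values used by our simulator.

### 2.1 Feistel Chains

Let $V=\mathbb F_2^n$ and $N=2^n$. Let $G=(G_1,\dots,G_6)$ be functions from an $\mathbb F_2$-vector space to itself. A *chain* of $G$ is a tuple $c=(c_0,\dots,c_7)$ with
$$c_{i-1}+c_{i+1}=G_i(c_i)\qquad(1\le i\le 6).$$
Any two consecutive coordinates determine a chain. Its *left end* is $(c_0,c_1)$, its *middle* is $(c_3,c_4)$, and its *right end* is $(c_6,c_7)$. The six-round Feistel permutation $\Psi_G$ maps left ends to right ends.

A *site* is a pair $(i,x)$, with *round* $i$, *point* $x$, and *value* $G_i(x)$. For a set $X$ of sites, $X_i$ is its set of points in round $i$. A chain $c$ *lies in* $X$ if $c_i\in X_i$ for $1\le i\le6$. The *mirror* of a statement replaces each index $i$ by $7-i$. Sums of sets are taken elementwise.

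### 2.2 Indifferentiability

A computationally unbounded distinguisher $\mathcal D$ makes at most $q$ queries in total, to six round functions and to a permutation in either direction.

- In the *real world*, it interacts with $(F,\Psi_F)$, where $F_1,\dots,F_6:V\to V$ are independent uniform functions.
- In the *ideal world*, it interacts with $(\mathrm{Sim}^P,P)$, where $P$ is a uniform permutation of $V^2$. The simulator may query $P$ and $P^{-1}$ but does not see the permutation queries of $\mathcal D$.

The *advantage* of $\mathcal D$ is the absolute difference of its acceptance probabilities. The network is *indifferentiable* if some simulator running in time $\mathrm{poly}(q,n)$ makes this advantage negligible for every $\mathcal D$ with polynomially bounded $q$. We may assume that $\mathcal D$ is deterministic.

### 2.3 Formal Values

Starting from $V$, repeatedly adjoin a new basis vector $[i,x]$ for each round $i$ and each vector $x$ constructed so far. Call the union $\widehat V$. Elements of $V$ are *constants*, and the vectors $[i,x]$ are *symbols*.

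Each vector is uniquely a constant plus a finite sum of distinct symbols. We say that these symbols *occur* in it; symbols nested inside them do not count. The *depth* of $[i,x]$ is one plus the largest depth of a symbol occurring in $x$, and is one if $x$ is constant.

Concrete functions $F$ define a linear map $\mathrm{ev}_F:\widehat V\to V$ that fixes constants and satisfies
$$\mathrm{ev}_F([i,x])=F_i(\mathrm{ev}_F(x)).$$

For functions $G$ on $\widehat V$, a site $(i,x)$ is *free* if $G_i(x)=[i,x]$. A finite set $Y$ of sites is *self-contained* if every symbol occurring in one of its points or values is the symbol of a free site of $Y$.

An *assignment* for such a set is a linear map $\lambda$, from the span of $V$ and these symbols to $V$, that fixes constants. If $\lambda$ is injective on the points of $Y$, we write $\lambda(Y)$ for the table with value $\lambda(G_i(x))$ at $(i,\lambda(x))$ for each $(i,x)\in Y$.

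## 3 OUR METHOD

Our simulator maintains a table of round function values. We first say when the table needs no further completions (Section 3.1). We then extend such a table formally so that it agrees with all of $P$ (Section 3.2). Each query is answered by making a finite part of this extension concrete (Section 3.3).

### 3.1 Triggers And Closed Tables

**Definition 1.** A set $X$ of sites *triggers* a chain $c$ of $G$ if one of the following holds:

- **(T1)** $c_3\in X_3$ and $c_4\in X_4$;
- **(T2)** $c_1\in X_1$, $c_2\in X_2$, and $c_3\in X_3\cup(X_5+G_4(X_4))$;
- **(T3)** $c_1\in X_1$, $c_6\in X_6$, and $c_2\in X_2+X_6+X_6$;
- the mirror **(T2′)** of (T2), or the mirror **(T3′)** of (T3).

A *table* is a finite set $S$ of sites with constant points and constant values $f_i(x)$. An *entry* of $P$ is a tuple $e=(e_0,e_1,e_6,e_7)$ with $P(e_0,e_1)=(e_6,e_7)$. It is *complete* if it consists of the ends of a chain of the table.

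If $e_1\in S_1$, put $e_2=e_0+f_1(e_1)$. If also $e_2\in S_2$, put $e_3=e_1+f_2(e_2)$. Define $e_5$ and $e_4$ by the mirror rules. Conditions (T2), (T3), and their mirrors now make sense for entries, with $X=S$.

**Definition 2.** A table $S$ is *closed* if:

1. every pair in $S_3\times S_4$ is the middle of a complete entry; and
2. every entry satisfying (T2), (T3), (T2′), or (T3′) is complete.

The empty table is closed.

### 3.2 A Formal Extension Of The Table

Fix a closed table $S$. An incomplete entry $e$ has *type L* if $e_1\in S_1$ and $e_2\in S_2$. In that case (T2) gives $e_3\notin S_3$, and (T3) gives $e_6\notin S_6$. *Type R* is the mirror, so no entry has both types. All other incomplete entries have *type C*.

We fill in the missing coordinates of each incomplete entry. Put $e_2=e_0+[1,e_1]$ if $e_1\notin S_1$, and put $e_5=e_7+[6,e_6]$ if $e_6\notin S_6$. Table 1 supplies the remaining coordinates and designates two sites as *adapted*.

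| Type | Round $i$ | Adapted point $e_i$ | Value $e_{i-1}+e_{i+1}$ |
|---|---|---|---|
| R | 2 | $e_0+[1,e_1]$ | $e_1+e_5+[4,e_4]$ |
| R | 3 | $e_5+[4,e_4]$ | $e_0+e_4+[1,e_1]$ |
| C | 3 | $e_1+[2,e_2]$ | $e_2+e_6+[5,e_5]$ |
| C | 4 | $e_6+[5,e_5]$ | $e_1+e_5+[2,e_2]$ |
| L | 4 | $e_2+[3,e_3]$ | $e_3+e_7+[6,e_6]$ |
| L | 5 | $e_7+[6,e_6]$ | $e_2+e_6+[3,e_3]$ |

*Table 1: Adapted sites. Every $e_j$ in these expressions is constant, except possibly $e_2$ and $e_5$ in type C.*

An adapted point is never constant. Together with its round, it reveals the type and two consecutive coordinates, and hence one end of the entry. So each adapted site belongs to exactly one entry, and we can define $G_i:\widehat V\to\widehat V$ by
$$
G_i(x)=\begin{cases}
f_i(x)&\text{if }x\in S_i,\\
e_{i-1}+e_{i+1}&\text{if }(i,x)\text{ is an adapted site of }e,\\
[i,x]&\text{otherwise.}
\end{cases}\tag{1}
$$

The other four sites of an incomplete entry are in $S$ or free. This is clear when their points are constant. The only remaining cases are $(2,e_0+[1,e_1])$ in type C and its mirror. That site could only be adapted for a type R entry with the same left end, and there is none.

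Thus every entry of $P$ extends to a chain of $G$, with which we identify it. We call these chains *anchored*. A chain is anchored as soon as one of its ends consists of two constants.

### 3.3 Planning And Scheduling

An unanchored chain can be made to agree with $P$ by fixing one end and reading off the other. This requires the other end to be undetermined when the query is made.

**Definition 3.** A *schedule* for a set of unanchored chains orders them and designates an input end and an output end for each. The two output coordinates of each chain must be linearly independent modulo the span of $V$, its input coordinates, and the end coordinates of all earlier chains.

Put $m=26q^6$. The simulator starts with the empty table and answers each query by Algorithm 1. Any unspecified choice follows a fixed deterministic rule.

> **Algorithm 1: Answering a query $(i,x)$**
>
> 1. **Plan.** Define $G$ by (1) and set $X=S\cup\{(i,x)\}$. Repeatedly evaluate and add a chain that is triggered by $X$ and does not lie in $X$. Apply (T3) and (T3′) only to anchored chains. Fail with *overflow* as soon as some $|X_j|>m$.
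> 2. **Schedule.** Find a schedule for the unanchored chains lying in $X$. Fail with *deadlock* if there is none.
> 3. **Sample.** Start with the identity map $\lambda$ on $V$. To *draw* a vector outside the current domain of $\lambda$, give it a uniform image in $V$, called a *coin*, and extend linearly. Drawing a vector already in the domain does nothing. For each scheduled chain, draw its input coordinates, query $P$ or $P^{-1}$ on their images, and extend $\lambda$ to send its output end to the answer. Finally, draw the symbols of all free sites of $X$.
> 4. **Check.** Fail with *accident* unless $\lambda$ is injective on the points of $X$ and $\lambda(X)$ is closed. Otherwise replace the table by $\lambda(X)$ and return $f_i(x)$.

Lemma 2 shows that a finished plan is self-contained, so Step 3 produces an assignment for it.

For example, suppose $\mathcal D$ privately queries an entry $e$ and then asks for $F_1(e_1)$, $F_6(e_6)$, and $F_2(e_2)$. At the third call, $e$ has type C and (T3) adds its chain. The simulator draws $[2,e_2]$ and $[5,e_5]$, which determine the adapted sites in rounds 3 and 4.

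## 4 THEORETICAL RESULTS

A simulator must be both convincing and efficient. We address these requirements in turn. All implied constants are absolute.

### 4.1 Indifferentiability

**Theorem 1 (Six Rounds Suffice).** *Against the simulator of Algorithm 1, every distinguisher making at most $q$ queries has advantage $O(q^{100}/2^n)$. The simulator makes $O(q^{25})$ permutation queries and runs in time $\mathrm{poly}(q,n)$.*

The proof occupies Appendices B–G. Accidents are chance collisions, which we bound directly in the ideal world. We then couple accident-free ideal executions with real ones, so the other two failures can be studied in the real world. There we exclude overflow by constructing a small set containing every plan. We exclude deadlock by ordering chains according to when their middle sites were first evaluated. The sumsets in (T2) and (T3) remove the two obstructions to this order being a schedule.

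The simulator uses $q$ only in its overflow test. Removing the test gives a simulator independent of $q$, with the same advantage bound, whose resource bounds hold except with probability $O(q^{100}/2^n)$.

**Corollary 1.** *For fixed $r$, the $r$-round Feistel network with independent random round functions is indifferentiable from a random permutation if and only if $r\ge6$.*

*Proof.* Indifferentiability survives appending rounds. The simulator samples the extra round functions itself, obtaining a permutation $\Phi$, and runs the original simulator on $\Phi^{-1}\circ P$. This permutation is uniform and independent of the extra functions. A distinguisher for the longer network therefore gives one for the shorter network with the same advantage and no more queries.

Theorem 1 now covers $r\ge6$. Coron et al. (2008) proved that the five-round network is not indifferentiable, which excludes $r\le5$. ∎

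Giving each round function a key as an additional input yields a six-round ideal cipher construction. One runs a separate simulator for each key, and a hybrid argument over the queried keys costs a factor of $q$.

### 4.2 Time Complexity

Put $t=qm^4=O(q^{25})$.

**Proposition 1.** *For every permutation $P$ and all coins, the simulator makes $O(t)$ permutation queries and runs in time $\mathrm{poly}(q,n)$.*

*Proof.* We store each symbol once and refer to it by a pointer. Evaluating $G$ at a site takes at most one permutation query, since Table 1 identifies the only entry for which the site could be adapted.

A plan has $O(m)$ sites. To test (T3), enumerate $(c_1,c_2)\in X_1\times(X_2+X_6+X_6)$ and query $P$ whenever the left end is constant. With answers cached, Step 1 makes $O(m^4)$ queries. The same enumeration checks closedness in Step 4, and Step 3 makes at most $m^2$ queries.

To find a schedule, use Gaussian elimination to find a chain that can come last, remove it, and repeat. A schedule restricts to every subset of its chains, so this procedure succeeds whenever a schedule exists. ∎

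## 5 CONCLUSION

We proved that six is the least number of Feistel rounds achieving indifferentiability from a random permutation. Our exponents are not optimized, and the bound gives no useful guarantee at practical block lengths. Matching the concrete security known for eight rounds is a natural next step. Another is to see whether formal planning can reduce the round count of other constructions in which completions interfere.

## REFERENCES

M. Ambrona, P. Farshim, and P. Harasser. Block ciphers in idealized models: Automated proofs and new security results. IACR ePrint 2024/1584, 2024.

J.-S. Coron, J. Patarin, and Y. Seurin. The random oracle model and the ideal cipher model are equivalent. *CRYPTO*, 2008.

D. Dachman-Soled, J. Katz, and A. Thiruvengadam. 10-round Feistel is indifferentiable from an ideal cipher. *EUROCRYPT*, 2016.

Y. Dai and J. Steinberger. Indifferentiability of 10-round Feistel networks. IACR ePrint 2015/874, 2015.

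Y. Dai and J. Steinberger. Indifferentiability of 8-round Feistel networks. *CRYPTO*, 2016.

T. Holenstein, R. Künzler, and S. Tessaro. The equivalence of the random oracle model and the ideal cipher model, revisited. *STOC*, 2011. arXiv:1011.1264.

M. Luby and C. Rackoff. How to construct pseudorandom permutations from pseudorandom functions. *SIAM Journal on Computing*, 17(2), 1988.

A. Mandal, J. Patarin, and Y. Seurin. On the public indifferentiability and correlation intractability of the 6-round Feistel construction. *TCC*, 2012.

U. Maurer, R. Renner, and C. Holenstein. Indifferentiability, impossibility results on reductions, and applications to the random oracle methodology. *TCC*, 2004.

J. Patarin. The "coefficients H" technique. *Selected Areas in Cryptography*, 2008.

I. Rakotonirina, M. Ambrona, A. Aguirre, and G. Barthe. Symbolic synthesis of indifferentiability attacks. *ASIA CCS*, 2022.

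V. Shoup. Lower bounds for discrete logarithms and related problems. *EUROCRYPT*, 1997.

## A RELATED WORK

Detecting partial chains and adapting two rounds goes back to Coron et al. (2008), whose full simulator also looks for certain XOR relations. Completing all middle pairs is used by Holenstein et al. (2011), following Seurin, and by Mandal et al. (2012). Dai and Steinberger (2016) leave values pending so that a family of chains can be completed together. We postpone every new value in a call, including values at points that are themselves still unknown.

Our comparison of the two worlds is a transcript count in the style of Patarin (2008), and is related to the randomness mapping of Holenstein et al. (2011). Replacing random values by indeterminates is familiar from generic group arguments (Shoup, 1997). For symmetric constructions, Rakotonirina et al. (2022) use symbolic methods to find indifferentiability attacks, and Ambrona et al. (2024) use them to automate security proofs. The proof of Theorem 1 below relies on no external theorem.

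## B SELF-CONTAINED SETS

Throughout the proof we assume that $t^4/N$ is below a small absolute constant, since otherwise the advantage bound is trivial.

**Lemma 1 (Realizing formal values).** *Let $Y$ be self-contained for some functions $G$ on $\widehat V$, with $d$ free sites. Let $Z$ be a finite subset of the domain of its assignments, containing all its points.*

1. *At least $(1-|Z|^2/N)N^d$ assignments are injective on $Z$.*
2. *With probability at least $(1-|Z|^2/N)N^{d-|Y|}$, a uniform $F$ extends $\lambda(Y)$ for one of these assignments. In that case $\lambda$ agrees with $\mathrm{ev}_F$, and*
$$\mathrm{ev}_F(G_i(x))=F_i(\mathrm{ev}_F(x))\quad\text{for all }(i,x)\in Y.\tag{2}$$

*Proof.* Under a uniform assignment, the difference of two distinct vectors is either a nonzero constant or uniform. A union bound gives the first claim.

For each such $\lambda$, the function $F$ extends $\lambda(Y)$ with probability $N^{-|Y|}$. If it does, induction on depth shows that $\lambda$ agrees with $\mathrm{ev}_F$ on the symbols of $Y$. So these events are disjoint, and each implies (2). ∎

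**Lemma 2 (Finished plans).** *If Step 1 finishes with plan $X$, then $X$ is self-contained. Moreover, if $X$ contains an adapted site of an entry $e$, then $e$ lies in $X$.*

*Proof.* Let $W$ be the smallest subspace containing $V$ such that $[i,x]\in W$ whenever $(i,x)$ is a free site of $X$ and $x\in W$. A vector belongs to $W$ exactly when every symbol occurring in it arises in this way.

Suppose $X$ contains an adapted site $(i,e_i)$ with $e_i\in W$. We claim that $e$ lies in $X$. By mirror symmetry there are three cases.

- *Type R, round 2.* Here $[1,e_1]\in W$, so $e_1\in X_1$. Since $e_5\in S_5$ and $e_6\in S_6$, condition (T3′) holds.
- *Type R, round 3.* Here $[4,e_4]\in W$, so $e_4\in X_4$ and (T2′) holds.
- *Type C, round 3.* Here $e_2\in X_2\cap W$. Either $e_1\in S_1$ or $[1,e_1]$ occurs in $e_2$. In both cases $e_1\in X_1$, so (T2) holds.

This proves the claim. The formulas of Section 3.2 then put all coordinates of $e$ in $W$. Consequently, every site of $X$ whose point is in $W$ also has its value in $W$.

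Now follow the additions in Step 1. The initial points are constants. Each added chain has two consecutive coordinates that are sums of earlier points, so inductively they are in $W$. By the preceding paragraph, all its coordinates are in $W$. Hence all points and values of $X$ are in $W$, and both assertions follow. ∎

## C ACCIDENTS

We stop the ideal experiment at the first failure. At any moment, $E$ denotes the set of entries queried so far by either party.

**Lemma 3.** *The probability of an accident is $O(qt^2/N)$.*

*Proof.* Condition on the history up to Step 3 of some call. Then $P$ is uniform subject to $E$. Let $X$ have $d$ free sites and $k$ unanchored chains. By Lemma 2 and Definition 3, Step 3 uses $d-2k$ coins.

Let $Z$ consist of the end coordinates of entries in $E$, the points of $X$, the sets
$$X_1+G_2(X_2),\qquad X_5+G_4(X_4),\qquad X_2+X_6+X_6+G_1(X_1),$$
and their mirrors. Then $|Z|=O(t)$, and $Z$ contains all coordinates of chains lying in $X$.

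Fix an assignment injective on $Z$. Distinct chains have distinct left ends, and no unanchored chain has a constant end. So the images of the $k$ left ends differ from one another and from the left ends in $E$. The same holds on the right. Step 3 therefore produces this assignment with probability at least $N^{-(d-2k)}N^{-2k}=N^{-d}$. By Lemma 1, it produces an assignment injective on $Z$ except with probability $O(t^2/N)$.

Suppose it does. Every chain lying in $X$ maps to a complete entry of the new table, so (T1) gives the first condition of Definition 2. If an entry $e$ satisfies (T2) for the new table, lift $(e_1,e_2)$ to $X_1\times X_2$. By injectivity, the resulting chain of $G$ satisfies (T2). It lies in $X$, and so $e$ is complete.

Next suppose $e$ satisfies (T3) for the new table. Its left end is the image of the left end of a chain $c$ with $c_1\in X_1$ and $c_2\in X_2+X_6+X_6$.

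- If $e$ was queried before Step 3, injectivity gives $(c_0,c_1)=(e_0,e_1)$ and $e_6\in X_6$. Then $c$ is anchored and satisfies (T3), so $e$ is complete.
- If $e$ was queried in Step 3, it is complete by construction.

The mirror statements hold as well. Thus the check can fail only if a new query in Step 4 returns $e_6\in\lambda(X_6)$ in the forward direction, or $e_1\in\lambda(X_1)$ in the backward direction. Each of the $O(m^4)$ queries does so with probability $O(m/N)$. Summing over the calls proves the lemma. ∎

## D COUPLING THE TWO WORLDS

A *transcript* $\tau$ records all queries, answers, and coins of an ideal execution. Write $p(\tau)$ for its probability.

We also define a *shadow run*, which is a deterministic function of concrete round functions $F$. It runs $\mathcal D$ and the simulator with three changes:

- Each permutation query is answered by evaluating the six rounds of $\Psi_F$ in the direction of the query.
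- When Step 1 finishes, $F$ is evaluated at the $\mathrm{ev}_F$-images of the free sites of $X$, in nondecreasing order of the depths of their symbols.
- The coin for a drawn vector $w$ is $\mathrm{ev}_F(w)$.

By Proposition 1 and Lemma 2, the shadow run evaluates $F$ at $O(t)$ sites.

Consider a transcript $\tau$ without an accident; it may end in overflow or deadlock. Let $S$ be its last table, $G$ the extension (1), and $E$ its queried entries. Let $X$ be the plan at the moment of failure, or $X=S$ if there is no failure. Let $Y$ consist of $X$ and the sites of all entries in $E$. The transcript determines $Y$ and its values.

**Lemma 4.** *There are disjoint events $\Omega_\tau$, indexed by transcripts without an accident, such that*
$$\Pr[F\in\Omega_\tau]\ge(1-O(t^2/N))\,p(\tau).$$
*For $F\in\Omega_\tau$, the map $\mathrm{ev}_F$ is injective on the points of $Y$, equation (2) holds, and the shadow run produces $\tau$. The real interaction of $\mathcal D$ with $F$ also agrees with its view in $\tau$, up to the end of $\tau$.*

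*Proof.* The set $Y$ is self-contained. Indeed, evaluating an adapted site queries its entry, so the symbols in its value belong to free sites of an entry in $E$. Every point added to $X$ is a sum of constants and previously obtained points and values.

Let $\Omega_\tau$ be the event of Lemma 1, with $Z$ the set of points of $Y$. If $E$ contains $h$ incomplete entries, then $Y$ has exactly $|S|+2h$ sites that are not free. Hence
$$\Pr[F\in\Omega_\tau]\ge(1-O(t^2/N))\,N^{-|S|-2h}.\tag{3}$$

We next count coins. Consider a successful call whose plan has $d$ free sites, $k$ unanchored chains, and $k'$ previously incomplete anchored chains. By Lemma 2, the table gains $d+2k'$ sites. Since chains lying in the plan correspond to middle pairs, the number of complete entries grows by $k+k'$. The call uses $d-2k$ coins.

Every complete entry has been queried, so $\tau$ contains $|S|-2(|E|-h)$ coins in total. Therefore
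$$p(\tau)=N^{-|S|+2(|E|-h)}\prod_{j=0}^{|E|-1}\frac1{N^2-j}\le(1+O(t^2/N^2))\,N^{-|S|-2h}.$$
Together with (3), this gives the stated inequality.

On $\Omega_\tau$, the function $F$ extends $S$ and $\Psi_F$ agrees with $E$. This proves the assertion about the real interaction. Also, $F$ extends every earlier table, so induction on depth shows that each assignment used in $\tau$ agrees with $\mathrm{ev}_F$. The shadow run thus receives the same coins and answers as $\tau$, and produces $\tau$. In particular, the events are disjoint. ∎

## E OVERFLOW

Let $Q$ be the set of sites evaluated in the real interaction of $\mathcal D$ with $(F,\Psi_F)$, including those evaluated inside permutation queries. Then $|Q_i|\le q$ for each $i$.

**Lemma 5 (A small enclosing set).** *Except with probability $O(m^8/N)$, there is a set of sites that contains $Q$, has at most $m$ points per round, and contains every chain of $F$ that it triggers.*

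*Proof.* Condition on $Q$ and its values. Since $\mathcal D$ is deterministic, $F$ is uniform subject to those values. Define $H_i(x)=F_i(x)$ for $x\in Q_i$, and $H_i(x)=[i,x]$ elsewhere on $\widehat V$. We first construct the set for $H$.

**Construction.** Put
$$U=Q_1\cup(Q_3+F_2(Q_2)),\qquad U'=Q_6\cup(Q_4+F_5(Q_5)).$$
Let $\mathcal C$ consist of the chains of $H$ with $(c_1,c_2)\in U\times Q_2$ or $(c_5,c_6)\in Q_5\times U'$. Put
$$A=Q_3\cup\{c_3:c\in\mathcal C\},\qquad B=Q_4\cup\{c_4:c\in\mathcal C\}.$$
Let $M$ consist of $Q$ and the sites of all chains with middle in $A\times B$. We have $|\mathcal C|\le4q^3$, so $|A|,|B|\le5q^3$ and $|M_i|\le m$.

Every nonconstant element of $A$ has the form
$$y+[4,b],\qquad y\in Q_5,\quad b\in B\cap V,\quad b+F_5(y)\in U',\tag{4}$$
with $b\notin Q_4$, and the mirror statement holds for $B$. It follows that $M$ is self-contained. Since $M_3=A$ and $M_4=B$, every chain satisfying (T1) lies in $M$.

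**Checking (T2′) and its mirror.** First, if a chain $c$ lies in $M$ and $c_5\in Q_5$, then $c_6\in U'$. For $c_4\in Q_4$ this is the definition of $U'$. Otherwise $c_3=c_5+[4,c_4]$, and it follows from (4). Thus each element of $M_6$ either belongs to $U'$ or equals $c'_6=c'_4+[5,c'_5]$ for a chain $c'$ lying in $M$.

Now suppose $c$ satisfies (T2′). Only round-3 symbols occur in the elements of $B$, of $H_3(A)$, and of $M_2$. So no round-5 symbol occurs in $c_4=c_6+H_5(c_5)$. If $c_6\in U'$, this forces $c_5\in Q_5$, and hence $c\in\mathcal C$. Otherwise $c_6=c'_4+[5,c'_5]$ as above. Cancellation forces $c_5=c'_5$, and hence $c=c'$. In both cases $c$ lies in $M$.

**Checking (T3) and its mirror.** We show that every chain with $c_1\in M_1$ and $c_6\in M_6$ lies in $M$. Call $[i,x]$ *foreign* if $x\notin M_i$. No foreign symbol occurs in a point of $M$.

If $c$ does not lie in $M$, at least one of $[3,c_3]$ and $[4,c_4]$ is foreign. Choose a foreign one of greatest depth, say $s=[4,c_4]$. It cannot occur in $c_3$, since $[3,c_3]$ would then be foreign and deeper. So $s$ occurs in $c_5=c_3+s$. Then $[5,c_5]$ is foreign and too deep to occur in $c_4$. It therefore occurs in $c_6$, giving $c_6\notin M_6$. The mirror case gives $c_1\notin M_1$.

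**Passing to $F$.** Enlarge $M$ by the sites of all chains with
$$(c_1,c_2)\in M_1\times\big(M_2\cup(M_2+M_6+M_6)\big)$$
or satisfying the mirror condition. The enlarged set is self-contained and has $O(m^4)$ sites, of which only those in $Q$ are not free. Let $Z$ consist of its points, the set $M_5+H_4(M_4)$, and the mirror of that set.

Apply Lemma 1 and divide by the probability $N^{-|Q|}$ of the conditioning event. Except with conditional probability $O(m^8/N)$, the map $\mathrm{ev}_F$ is injective on $Z$ and (2) holds for $H$ on the enlarged set. Every chain of $F$ triggered by $\mathrm{ev}_F(M)$ is then the image of a chain in the enlarged set. By injectivity that chain is triggered by $M$, so it lies in $M$. Hence $\mathrm{ev}_F(M)$ is the required set. ∎

**Lemma 6.** *If $\tau$ ends in overflow and $F\in\Omega_\tau$, then no set as in Lemma 5 exists.*

*Proof.* Suppose there is such a set $M^*$. By Lemma 4, all round queries of $\mathcal D$ in $\tau$, including the last, belong to $Q\subseteq M^*$.

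Equation (2) holds on the plan of each call, for that call's extension $G$. So whenever the simulator adds a triggered chain, its image under $\mathrm{ev}_F$ is a chain of $F$ triggered by the image of the current plan. Triggers are monotone in the set of sites. By induction over all additions, the image of every plan is contained in $M^*$. Injectivity on the last plan gives $|X_i|\le m$ for all $i$, a contradiction. ∎

## F DEADLOCK

Call a site in round 3 or 4 a *middle site*. Order the middle sites of the shadow run by their first evaluation, writing $\prec$ for this order. We name a site by its point when its round is clear. Consider the following property, together with its mirror.

> **(★)** If $(4,b)\prec(3,a)$, then $b+F_3(a)\ne b'+F_3(a')$ for every other pair $(a',b')$ with $(3,a'),(4,b')\preceq(3,a)$.

In words, the chain with middle $(a,b)$ shares its round-2 point with no other chain whose middle sites come no later than $a$. The case $a'=a$ is automatic. Each other equality has probability $1/N$ when $F_3(a)$ is first evaluated. So (★) and its mirror hold except with probability $O(t^4/N)$.

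**Lemma 7 (A schedule exists).** *If $\tau$ ends in deadlock and $F\in\Omega_\tau$, then (★) or its mirror fails.*

*Proof.* Suppose both hold. We construct a schedule for the last plan $X$, contradicting deadlock.

**The order on formal sites.** The shadow run evaluates exactly the images of the sites in $Y$. By injectivity, we can transfer $\prec$ and (★) to $Y$ and $G$. An adapted site of $e\in E$ is not in $S$, is not free, and lies on no other anchored chain. Hence:

> **(†)** An adapted site of $e\in E$ is first evaluated during the first query of $e$.

Call a middle site of $X$ *late* if it is neither in $S$ nor on an entry in $E$. Late sites are free. They follow all other middle sites and are ordered by depth. A middle site that is not late either has a constant point or is an adapted site of an entry in $E$.

Order the unanchored chains of $X$ by their later middle site, breaking ties arbitrarily. Fix one of them, $c$, with middle $(a,b)$. By symmetry assume $b\prec a$. We designate the left end of $c$ as its output.

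Let $K$ be the set of chains lying in $X$ with both middle sites $\preceq a$. It contains $c$ and all earlier scheduled chains. Let $\mathcal L$ list the two middle points and six values of every chain in $K$, omitting only the contributions $G_1(c_1)$ and $G_2(c_2)$ of $c$. The span of $\mathcal L$ contains $c_2,\dots,c_7$ and every coordinate of every other chain in $K$. The main step is the following.

**Claim.** *Some symbol $s$ occurs in $G_2(c_2)$ and in no member of $\mathcal L$.*

We first dispose of late points. They appear in $\mathcal L$ only if $a$ is late. In that case $[3,a]$ does not occur in $b$. For late $b$ this follows from the depth order. For other $b$, Table 1 shows that such an occurrence would put $a$ on a type L entry in $E$.

So, when $a$ is late, $[3,a]$ occurs in $c_2=b+[3,a]$. The site $(2,c_2)$ is then free, and $[2,c_2]$ is too deep to occur in a late point $\preceq a$. Late points can therefore be ignored in the three cases below.

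**Case 1: $c_2\in S_2$.** We show that this is impossible. Neither $a$ nor $b$ is late, and the same symbols occur in $b$ and in $G_3(a)$. Table 1 leaves three possibilities.

*(i) Both are constant.* Then $a\in S_3$. We have $b\notin S_4$, since $c$ is unanchored. So $b=e_4$ for an incomplete entry $e$ of type R. But $b=c_2+f_3(a)\in S_2+f_3(S_3)$. Thus $e$ satisfies (T2′), contrary to closedness of $S$.

*(ii) Both contain exactly the symbol $[3,a]$.* Then $b=e_4$ for a type L entry with $e_3=a$. So $c=e$ is anchored, a contradiction.

*(iii) Both contain exactly one symbol, of round 5.* Then $a=e_3$ and $b=e'_4$ for type C entries $e,e'$ with $e_5=e'_5$, and $e_2$ is constant. In particular $e_1\in S_1$. Since $c$ is unanchored, $e\ne e'$. A nonconstant $e_5=e_7+[6,e_6]$ would determine the entry, so $e_5$ is constant and $e_6,e'_6\in S_6$. Now
$$c_2=b+G_3(a)=e_2+e_6+e'_6 .$$
Thus $e_2\in S_2+S_6+S_6$, and $e$ satisfies (T3). This again contradicts closedness.

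**Case 2: $(2,c_2)$ is free.** Take $s=[2,c_2]$. By (★), no other chain of $K$ uses this site. By Table 1, any remaining occurrence of $s$ in $\mathcal L$ comes from a middle site $\preceq a$ of a type C entry $e\in E$ with $e_2=c_2$.

We have $e_3\ne a$, since otherwise $e=c$. So one middle site of $e$ strictly precedes $a$. By (†), the two middle sites of $e$ are consecutive in the order, and hence both are $\preceq a$. Then $e_2=c_2$ contradicts (★).

**Case 3: $(2,c_2)$ is adapted.** Then $c_2=e_2$ for a type R entry $e\in E$, and again $e_3\ne a$. Take $s=[4,e_4]$, which occurs in $G_2(c_2)$.

By (★) for $(a,b)$, the later middle site of $e$ comes after $a$. That site cannot be $e_3$, or the pair $(a,b)$ would violate (★) for $(e_3,e_4)$. So $e_4$ follows both $a$ and $e_3$. By (†), $e_3$ is first evaluated in the first query of $e$, and that query also evaluates $e_4$. Hence $e_4$ is first evaluated in that query, immediately after $e_3$, and
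$$a\prec e_3\prec e_4 .$$

Any other type R entry $e'\in E$ with $e'_4=e_4$ must be first queried after $e$. By (†), it has $e_4\prec e'_3$. Applying (★) to $(e'_3,e_4)$ shows that no chain of $K$ uses $(2,e'_2)$.

By Table 1, $s$ could enter $\mathcal L$ only through the value $G_4(e_4)$, the points $e_3$ or $e'_3$, or the values $G_2(e_2)$ or $G_2(e'_2)$. The middle sites listed here all follow $a$. We have just excluded $(2,e'_2)$, and by (★) only $c$ uses $(2,e_2)$ within $K$. This proves the claim.

**Independence of the output.** The symbol $s$ occurs in $c_1=a+G_2(c_2)$. So $c_1$ is nonconstant and differs from the round-1 point of every other chain in $K$. No round-1 site is adapted, so $G_1(c_1)$ is the symbol $s'=[1,c_1]$.

This symbol occurs in no member of $\mathcal L$. It is not the value of another free site. The round-1 symbols arising in Table 1 all have constant arguments. If $a$ is late, then $s'$ is deeper than $s$ and so occurs in no late point $\preceq a$.

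Thus $s$ occurs in $c_1$ but not in $c_0=c_2+s'$, while $s'$ occurs in $c_0$ but not in $c_1$. Neither occurs in $\mathcal L$. So $c_0$ and $c_1$ are linearly independent modulo $V+\operatorname{span}\mathcal L$, as Definition 3 requires. ∎

## G INDIFFERENTIABILITY THEOREM

*Proof of Theorem 1.* Proposition 1 gives the resource bounds.

**Bounding failure.** By Lemmas 5–7, the disjoint events $\Omega_\tau$ for transcripts ending in overflow or deadlock have total probability $O(m^8/N+t^4/N)$. By Lemma 4, these transcripts have total ideal probability $O(t^4/N)$. Adding Lemma 3 shows that the simulator fails with probability $O(t^4/N)$.

**Comparing outputs.** If $\tau$ ends without failure, then on $\Omega_\tau$ the distinguisher has the same view in the real world as in $\tau$. Summing Lemma 4 gives, for each $j\in\{0,1\}$,
$$\Pr_{\rm real}[\mathcal D=j]\ \ge\ (1-O(t^2/N))\Pr_{\rm ideal}[\mathcal D=j\text{ and no failure}].$$
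The advantage is therefore $O(t^4/N)=O(q^{100}/2^n)$. ∎
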